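\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\proofname}{\normalfont\scshape Proof}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }

\begin{document}

\title[The null condition for dispersive systems]{Bilinear oscillatory integrals and the null condition for dispersive systems in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35B40; Secondary 35B34, 35Q55, 42B20}
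\keywords{Pseudo-products; space-time resonances; null condition; scattering}

\begin{abstract}
We study systems of dispersive equations on $\R^3$ coupled by quadratic pseudo-products. For analytic dispersion relations with non-degenerate Hessian and smooth compactly supported symbols, we show that small solutions are global and obey the natural $L^3$ decay estimate if and only if a null condition holds. This condition only concerns output frequencies which resonate with an open set of inputs; the space-time resonant set is otherwise arbitrary. The data are small in $L^p\cap L^2$ for some $p<3/2$, without weights. The proof combines a Lebesgue space estimate for bilinear oscillatory integrals with an induction on dyadic times. It extends to unbounded frequencies, and yields small data scattering for semilinear Klein-Gordon systems with arbitrary positive masses and arbitrary anisotropic metrics.
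\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

\subsubsection{Quadratic dispersive systems}

The pseudo-product with symbol $m$, in the sense of Coifman and Meyer, is the bilinear operator
$$
\widehat{T_m(f,g)}(\xi)=\int m(\eta,\xi-\eta)\widehat f(\eta)\widehat g(\xi-\eta)\,d\eta .
$$
Our subject is the behaviour for large time of the small solutions of
\begin{equation}\label{sys}
\partial_t u_j+iP_j(D)u_j=\sum_{k,l=1}^N T_{m_{jkl}}(u_k,u_l),\qquad 1\le j\le N,\quad x\in\R^3,
\end{equation}
where the dispersion relations $P_j$ are real. We always symmetrize the symbols, so that $m_{jkl}(\eta,\zeta)=m_{jlk}(\zeta,\eta)$. Nonlinearities involving $\overline{u_j}$ are included, since $\overline{u_j}$ can be added to the unknowns, with dispersion relation $-P_j(-\xi)$.

A solution \textit{scatters} if its profiles $e^{itP_j(D)}u_j(t)$ converge as $t\to\infty$. Deciding when this happens, for a general dispersion relation, was the motivation of Bernicot and Germain \cite{BG} for introducing bilinear oscillatory integrals. They also wrote the scattering map as a formal power series, and left its convergence aside.

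\subsubsection{The role of the dimension}

When the Hessians of the $P_j$ are non-degenerate, the dispersive estimate from $L^{3/2}$ to $L^3$ leads to
$$
\|u(t)\|_3\lesssim \eps t^{-1/2}+\int_0^t (t-s)^{-1/2}\|u(s)\|_3^2\,ds
$$
for data of size $\eps$. This is the scheme of Strauss \cite{Strauss}. It would close for any power larger than $2$, and its analogue closes for quadratic terms in higher dimensions. Here it fails by a logarithm: if $\|u(s)\|_3\sim s^{-1/2}$, all the dyadic intervals of time contribute equally. In dimension three one must therefore use the oscillations.

\subsubsection{Resonances}

These are governed by the phases
$$
\phi_{jkl}(\xi,\eta)=P_j(\xi)-P_k(\eta)-P_l(\xi-\eta),
$$
since Duhamel's formula for the profiles involves the symbols $e^{is\phi_{jkl}}m_{jkl}$. In the method of Germain, Masmoudi and Shatah \cite{GMS}, one integrates by parts in $s$ or in $\eta$, and what remains is a neighbourhood of the space-time resonant set $\{\phi=0,\ \nabla_\eta\phi=0\}$. This set can be very singular, and the frequencies it produces can resonate again. We ask which of its features really matter.

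\subsection{Earlier work}

\subsubsection{Klein-Gordon systems}

The case of one quadratic Klein-Gordon equation was settled by Klainerman \cite{Kl} and Shatah \cite{Sh}. Space-time resonances appear when the speeds differ. Germain \cite{Ge} treated such systems under a condition which separates the frequencies produced by resonances from those which feed them. Ionescu and Pausader \cite{IP} replaced it by a non-degeneracy condition on the masses and speeds, which was removed by Deng \cite{De}. These works deal with radial dispersion relations and data in weighted spaces; the last two cover quasilinear equations.

\subsubsection{Schr\"odinger equations}

Global solutions were constructed for the nonlinearities $u^2$ and $\bar u^2$ by Hayashi and Naumkin \cite{HN} and in \cite{GMS}. For $|u|^2$, Ginibre and Hayashi \cite{GH} proved almost global existence, and Wang \cite{Wa} proved global existence when the symbol vanishes like a power of the output frequency. We refer to Su \cite{Su} for systems, and to Guo, Liu and Song \cite{GLS} for fractional dispersion. Data without weights have been reached for particular equations, by other methods; see Schottdorf \cite{Sc} and Bejenaru, Borges and Chan \cite{BBC}.

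\subsubsection{General dispersion relations}

Bernicot and Germain \cite{BG,BG2} estimated the interaction of two free waves under non-degeneracy or genericity assumptions on the phase. For the nonlinear problem, we know of no earlier theorem in dimension three which is free of such assumptions.

\subsection{Results}

The answer involves only the most extreme kind of resonance.

\begin{df}\label{df:null}
A point $(\xi,\eta)$ is \textit{totally resonant} for $(j,k,l)$ if $\phi_{jkl}(\xi,\cdot)$ vanishes identically near $\eta$. The system satisfies the \textit{null condition} if $m_{jkl}(\eta,\xi-\eta)=0$ at every such point.
\end{df}

The model of a total resonance is the term $|u|^2$ in a Schr\"odinger equation, at $\xi=0$. The name ``null condition'' is chosen by analogy with the theory of nonlinear wave equations.

Our main result is Theorem \ref{thm:iff}. For analytic dispersion relations with non-degenerate Hessian and symbols in $C_0^\infty$, it states that the null condition is \textit{necessary and sufficient} for the estimate
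$$
\sup_{T\ge0}\ \jb{T}^{1/4}\big\|u-u_{\rm lin}\big\|_{L^4([T,\infty),L^3)}\lesssim \big(\|u(0)\|_p+\|u(0)\|_2\big)^2
$$
to hold for small data. Here $1\le p<3/2$ and $u_{\rm lin}$ is the free evolution of $u(0)$. This is the decay $t^{-1/2}$ of free waves in $L^3$, averaged in time, and it implies scattering.

After fixing the hypotheses in \textit{Section \ref{sec:not}} and collecting linear estimates in \textit{Section \ref{sec:lin}}, we show in \textit{Section \ref{sec:free}} that the interaction of two free waves with $L^1$ data, over the times $s\sim2^n$, gains a factor $2^{-cn}$ on the estimate of Strauss.

In \textit{Section \ref{sec:nl}} we transfer this gain to the nonlinear problem. This gives Theorem \ref{thm:main}, a global existence theorem under a quantitative null condition, which allows unbounded frequencies. No structure is known for the waves created by resonances, and none is needed. The part of the solution created early is close to a free wave with $L^1$ data. The part created late is small, and only its square matters. The resulting gain is a mere power of $n$, but it is summable.

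\textit{Section \ref{sec:an}} derives the quantitative condition from Definition \ref{df:null}. \textit{Section \ref{sec:opt}} proves that the null condition is necessary, and that the exponents $3$ and $3/2$ cannot be increased. It also shows that the weighted norms used in the works quoted above cannot be propagated in this generality.

\textit{Section \ref{sec:app}} contains the applications. For the equation $\partial_tu+iP(D)u=T_m(u,u)$ considered in \cite{BG}, with a non-degenerate $P$ and $m\in C_0^\infty$, small data always scatter and the formal series converges. We also obtain small data scattering for
$$
(\partial_t+b_j\cdot\nabla)^2\varphi_j-\operatorname{div}(A_j\nabla\varphi_j)+M_j^2\varphi_j=Q_j(\varphi)
$$
with arbitrary $b_j\in\R^3$, $A_j>0$, $M_j>0$ and quadratic forms $Q_j$.

Our theorems are semilinear, and do not allow a loss of derivatives; in this respect they do not contain \cite{IP,De}. When the null condition fails, we prove that the decay estimate fails, and make no claim about blow-up.

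\section{Notations and hypotheses}\label{sec:not}

The Fourier transform is unitary, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, and $\jb{x}=(1+|x|^2)^{1/2}$. The constants $C$ (large), $c$ (small) and those implicit in $\lesssim$ may change from line to line. They depend on the system and on the exponents, but not on the parameters $n$, $k$, $R$, $\eps$ below. We fix $\chi\in C_0^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$, and set $\Pi_R=\chi(D/R)$. The spectrum of a function is the support of its Fourier transform.

Suppose that the symbols are factorized as
$$
m_{jkl}(\eta,\zeta)=a_j(\eta+\zeta)\,\mu_{jkl}(\eta,\zeta),\qquad \mu_{jkl}(\eta,\zeta)=\mu_{jlk}(\zeta,\eta).
$$
The factor $a_j$ will be $1$ for Schr\"odinger equations, a smoothing factor for Klein-Gordon equations, and a cut-off for compactly supported symbols. Let $0<\gamma\le1$. The first three hypotheses say nothing about resonances.

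\begin{itemize}
\item[(H1)] The functions $P_j$ and $a_j$ are smooth, and each of their derivatives has at most polynomial growth. The $a_j$ are bounded and non-negative, and $|\det\Hess P_j(\xi)|\gtrsim\jb{\xi}^{-C}$ on $\Supp a_j$.
\item[(H2)] $\|e^{-itP_j(D)}a_j(D)f\|_3\lesssim|t|^{-1/2}\|f\|_{3/2}$ for all $t\ne0$.
\item[(H3)] $\mu_{jkl}(\eta,\zeta)=\int e^{-i(y\cdot\eta+z\cdot\zeta)}\,d\nu_{jkl}(y,z)$, for complex measures satisfying $\int(1+|y|+|z|)^\gamma\,d|\nu_{jkl}|<\infty$.
\end{itemize}
The last one is the quantitative null condition. Put
$$
w_{jkl}(\xi,\eta)=a_k(\eta)\,a_l(\xi-\eta)\,|m_{jkl}(\eta,\xi-\eta)|.
$$
\begin{itemize}
\item[(N)] For $R\ge1$, $|\xi|\le R$ and $0<\delta\le1$,
$$
\int_{|\eta|\le R,\ |\phi_{jkl}(\xi,\eta)|\le\delta}w_{jkl}(\xi,\eta)\,d\eta\lesssim R^C\delta^\gamma .
$$
\end{itemize}
Note that $\gamma$ can always be decreased.

We use vector notation: $a(D)$ and $U(t)$ are the diagonal operators with entries $a_j(D)$ and $e^{-itP_j(D)}$, and
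$$
W(t)=U(t)a(D),\qquad \M(v,v')_j=\sum_{k,l}T_{\mu_{jkl}}(v_k,v'_l).
$$
We write $Wf$ for the free wave $t\mapsto W(t)f$. The bilinear map $\M$ is symmetric. By (H3) it is a superposition of products of translates, so it satisfies H\"older's inequality for all exponents in $[1,\infty]$. With the data $u(0)=a(D)f$, the system \eqref{sys} becomes
\begin{equation}\label{duh}
u(t)=W(t)f+\int_0^tW(t-s)\M(u,u)(s)\,ds .
\end{equation}

Let $I_0=[0,1]$ and $I_n=[2^{n-1},2^n]$ for $n\ge1$. The contribution of $I_n$ to the integral is denoted by
$$
D_n(v,v')(t)=\int_{I_n\cap[0,t]}W(t-s)\M(v,v')(s)\,ds .
$$
It is defined for all $t\ge0$ as soon as $v$ and $v'$ are known on $I_n$. Finally,
$$
[v]_n=2^{n/4}\|v\|_{L^4(I_n,L^3)},\qquad \|v\|_X=\sup_{n\ge0}\,[v]_n,\qquad \|v\|_Y=\|v\|_X+\|v\|_{L^\infty L^2}.
$$
The norm $\|v\|_X$ is equivalent to $\sup_{T\ge0}\jb{T}^{1/4}\|v\|_{L^4([T,\infty),L^3)}$.

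\section{The linear estimates}\label{sec:lin}

Both lemmas of this section are standard. The first is the stationary phase estimate, in which we need to follow the size of the frequencies.

\begin{lem}\label{lem:sp}
Assume {\rm(H1)}. Let $R,t\ge1$, and let $b$ be smooth and supported in $\Supp a_j\cap B(0,R)$. Then
$$
\sup_x\left|\int e^{i(x\cdot\xi-tP_j(\xi))}b(\xi)\,d\xi\right|\lesssim R^Ct^{-3/2}B,\qquad B=\max_{|\alpha|\le4}t^{-|\alpha|/2}\|\partial^\alpha b\|_\infty .
$$
\end{lem}

\begin{proof}
In the variable $\omega=\sqrt t\,\xi$, the phase $\Theta$ has derivatives of orders $2$ to $5$ bounded by $CR^C$. The operator $\jb{\nabla\Theta}^{-2}(1-i\nabla\Theta\cdot\nabla)$ leaves $e^{i\Theta}$ invariant. Its coefficients, and their derivatives up to order four, are $O(R^C\jb{\nabla\Theta}^{-1})$. Four integrations by parts therefore give the bound
$$
CR^CB\int_{\Supp b}\big\langle\sqrt t\,(x/t-\nabla P_j(\xi))\big\rangle^{-4}\,d\xi .
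$$
By (H1), $\Supp b$ is covered by $O(R^C)$ balls of radius $cR^{-C}$ on which $\nabla P_j$ is injective, with Jacobian at least $cR^{-C}$. It remains to take $\nabla P_j(\xi)$ as a new variable on each ball.
\end{proof}

Together with Bernstein's inequality, this shows that if $g$ has its spectrum in $B(0,R)$, then
\begin{equation}\label{disp}
\|W(t)g\|_q\lesssim R^C\jb{t}^{-3(\frac12-\frac1q)}\|g\|_1,\qquad 2\le q\le\infty .
\end{equation}
For $q=\infty$, interpolation with the $L^2$ bound also shows that (H2) follows from (H1) when the $a_j$ have compact support.

\begin{lem}\label{lem:str}
Assume {\rm(H1)--(H3)}. Then
\begin{equation}\label{lin}
\|Wf\|_{L^4(\R,L^3)}\lesssim\|f\|_2,\qquad \|Wf\|_Y\lesssim\|f\|_{3/2}+\|f\|_2,
\end{equation}
and
\begin{align}
\|D_n(v,v')\|_X+2^{n/4}\|D_n(v,v')\|_{L^\infty L^2}&\lesssim[v]_n[v']_n,\label{b1}\\
\|D_n(v,v')\|_X&\lesssim2^n\|v\|_{L^\infty(I_n,L^6)}\|v'\|_{L^\infty(I_n,L^2)}.\label{b2}
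\end{align}
\end{lem}

\begin{proof}
By (H2) and the Hardy-Littlewood-Sobolev inequality, the operator $F\mapsto\int W(t-s)F(s)\,ds$ maps $L^{4/3}L^{3/2}$ to $L^4L^3$, with or without the restriction $s<t$. The $TT^*$ argument, applied to $U(t)a(D)^{1/2}$, gives
$$
\Big\|\int W(-s)F(s)\,ds\Big\|_2\lesssim\|F\|_{L^{4/3}L^{3/2}},
$$
since $a$ is bounded. The first inequality of \eqref{lin} is the dual statement. It bounds $[Wf]_0$, and (H2) bounds $[Wf]_n$ for $n\ge1$.

Let now $F=\M(v,v')$ and $E=2^{n/4}\|F\|_{L^{4/3}(I_n,L^{3/2})}$. What precedes bounds $2^{n/4}\|D_n\|_{L^\infty L^2}$, $[D_n]_n$ and $[D_n]_{n+1}$ by $CE$. For $t\ge2^{n+1}$, (H2) gives
$$
\|D_n(t)\|_3\lesssim t^{-1/2}\|F\|_{L^1(I_n,L^{3/2})}\le t^{-1/2}E .
$$
Thus the left-hand side of \eqref{b1} is $O(E)$. By H\"older's inequality, $E$ is bounded by the right-hand side of \eqref{b1} and by that of \eqref{b2}.
\end{proof}

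\section{The case of two free waves}\label{sec:free}

The null condition is used only in the next proposition. The estimate involves the $L^1$ norms of the data and no weight, in the spirit of the $L^1\times L^1\to L^\infty$ bounds of \cite{BG}.

\begin{prop}\label{prop:free}
Assume {\rm(H1)--(H3)} and {\rm(N)}. If $R\ge1$ and $g,g'\in L^1$ have their spectra in $B(0,R)$, then
$$
\|D_n(Wg,Wg')\|_X\lesssim R^C\,2^{-\gamma n/32}\,\|g\|_1\|g'\|_1 .
$$
\end{prop}

\begin{proof}
Normalize $\|g\|_1=\|g'\|_1=1$, and set $D=D_n(Wg,Wg')$, $T=2^n$ and $\kappa=\gamma/8$. By \eqref{disp} and \eqref{b1}, we may assume $n\ge2$.

\step{The times $t\lesssim T^{2-\kappa}$.}
By \eqref{disp}, $\|\M(Wg,Wg')(s)\|_2\lesssim R^Cs^{-3/2}$. Minkowski's inequality and \eqref{lin} then give
\begin{equation}\label{L2}
\|D\|_{L^\infty L^2}+\|D\|_{L^4L^3}\lesssim R^CT^{-1/2}.
\end{equation}
Hence $[D]_\ell\lesssim R^CT^{-\kappa/4}$ whenever $2^{\ell-1}<T^{2-\kappa}$, as required.

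\step{The times $t\ge T^{2-\kappa}$.}
Note that $t\ge2T$. We claim that
\begin{equation}\label{Linf}
\|D(t)\|_\infty\lesssim R^Ct^{-3/2}T^{1-\gamma/4}.
\end{equation}
Combined with \eqref{L2}, this yields
$$
\|D(t)\|_3\le\|D(t)\|_2^{2/3}\|D(t)\|_\infty^{1/3}\lesssim R^Ct^{-1/2}T^{-\gamma/12},
$$
which bounds $[D]_\ell$ for all the remaining $\ell$.

To prove \eqref{Linf}, fix $(j,k,l)$ and drop these indices from $\phi$, $\mu$, $\nu$, $w$. Split $\nu=\nu'+\nu''$, where $\nu'$ is the restriction of $\nu$ to $\{|y|+|z|\le T^{1/2}\}$. By (H3), $\nu''$ has total mass $O(T^{-\gamma/2})$. The corresponding part of $\M(Wg,Wg')(s)$ has its spectrum in $B(0,2R)$ and an $L^1$ norm $O(R^CT^{-\gamma/2})$. By \eqref{disp}, its contribution to $\|D(t)\|_\infty$ is $O(R^Ct^{-3/2}T^{1-\gamma/2})$.

The symbol $\mu'$ associated with $\nu'$ satisfies
\begin{equation}\label{mu}
|\mu'-\mu|\lesssim T^{-\gamma/2},\qquad|\partial^\alpha\mu'|\lesssim T^{|\alpha|/2}.
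\end{equation}
Its contribution to $D(t,x)$ is a constant multiple of $\iint K(x,y,z)g_k(y)g'_l(z)\,dy\,dz$, where
\begin{gather*}
K(x,y,z)=\int e^{i((x-z)\cdot\xi-tP_j(\xi))}\,b(\xi)\,d\xi,\\
b(\xi)=\int e^{-i(y-z)\cdot\eta}\,E\big(\phi(\xi,\eta)\big)\,A(\xi,\eta)\,d\eta,\qquad E(\lambda)=\int_{T/2}^Te^{is\lambda}\,ds,\\
A(\xi,\eta)=a_j(\xi)a_k(\eta)a_l(\xi-\eta)\,\mu'(\eta,\xi-\eta)\,\chi\Big(\frac\eta R\Big)\chi\Big(\frac{\xi-\eta}R\Big).
\end{gather*}
The function $b$ is supported in $\Supp a_j\cap B(0,4R)$. Since $|E^{(r)}(\lambda)|\lesssim T^{1+r}\jb{T\lambda}^{-1}$, we have on the support of $A$
$$
|\partial_\xi^\alpha[E(\phi)]|\lesssim R^CT^{1+|\alpha|}\jb{T\phi}^{-1}.
$$
By \eqref{mu}, $|A|\le w+CT^{-\gamma/2}$, and each derivative falling on $A$ costs $CR^CT^{1/2}$ rather than $CR^CT$. Leibniz's rule gives, for $|\alpha|\le4$,
$$
|\partial^\alpha b(\xi)|\lesssim R^CT^{1+|\alpha|}\left(\int_{|\eta|\le2R}\frac{w(\xi,\eta)}{\jb{T\phi(\xi,\eta)}}\,d\eta+T^{-\gamma/2}\right).
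$$
In the integral, the region $|\phi|\le T^{-1/2}$ contributes $O(R^CT^{-\gamma/2})$ by (N), and its complement contributes $O(R^3T^{-1/2})$. Therefore $|\partial^\alpha b|\lesssim R^CT^{1+|\alpha|-\gamma/2}$, uniformly in $y$ and $z$. As $T/\sqrt t\le T^{\kappa/2}$, Lemma \ref{lem:sp} shows that
$$
|K(x,y,z)|\lesssim R^Ct^{-3/2}T^{1-\gamma/2+2\kappa}=R^Ct^{-3/2}T^{1-\gamma/4}.
$$
This proves \eqref{Linf}.
\end{proof}

\section{The case of the nonlinear system}\label{sec:nl}

\subsection{Global existence and scattering}

\begin{thm}\label{thm:main}
Assume {\rm(H1)--(H3)} and {\rm(N)}. Let $1\le p<3/2$ and $\sigma>0$. There exists $\eps_0>0$ such that, if
$$
\eps:=\|f\|_p+\|f\|_{H^\sigma}<\eps_0,
$$
then \eqref{duh} has a unique solution $u\in C([0,\infty),L^2)\cap L^4([0,\infty),L^3)$. There is $u_+\in L^2$ such that
$$
\|u-Wf\|_X\lesssim\eps^2,\qquad\|u(t)-U(t)u_+\|_2\lesssim\eps^2\jb{t}^{-1/4}.
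$$
The map $f\mapsto u_+$ is holomorphic from this ball of $L^p\cap H^\sigma$ to $L^2$, and is the sum of its Taylor series at $0$.
\end{thm}

\begin{proof}
No component index appears in this section, and the letters $k,\ell$ label intervals of time. We construct $u$ on $I_0,I_1,\dots$ in turn, in the form
$$
u=Wf+\sum_{\ell\ge0}u^\ell,\qquad u^\ell=D_\ell(u,u),
$$
and we set $A_\ell=\|u^\ell\|_X$. By \eqref{lin}, $\|Wf\|_X\le C_0\eps$. Let $K=2(C_0+2)$. Our induction hypothesis is that $u$ has been constructed on $I_\ell$ for all $\ell<n$, with
\begin{equation}\label{ind}
[u]_\ell\le K\eps,\qquad A_\ell\le\eps(1+\ell)^{-3}.
\end{equation}
It is empty for $n=0$.

\step{Step 1: construction on $I_n$.}
On $I_n$ the equation reads $u=v+D_n(u,u)$, where $v=Wf+\sum_{\ell<n}u^\ell$ is known and $[v]_n\le K\eps/2$. By \eqref{b1}, the right-hand side is a contraction of the ball $\{[u]_n\le K\eps\}$ if $\eps_0$ is small, independently of $n$. This defines $u$ on $I_n$. By \eqref{b1} again,
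\begin{equation}\label{crude}
A_\ell\lesssim\eps^2,\qquad\|u^\ell\|_{L^\infty L^2}\lesssim\eps^22^{-\ell/4}\qquad(\ell\le n).
\end{equation}
In particular $\|u(t)\|_2\lesssim\eps$ for $t\le2^n$. To continue the induction, it suffices to prove
\begin{equation}\label{goal}
A_n\lesssim\eps^2(1+n)^{-4}
\end{equation}
with a constant independent of $n$ and $\eps$. By \eqref{crude} we may suppose $n\ge1$.

\step{Step 2: the early and late parts of the solution.}
We use the following decomposition, whose proof is given in the next subsection.

\begin{prop}\label{prop:dec}
For each $0\le k<n$ there is a function $g_k$, with spectrum in $B(0,C2^{Ck})$ and $\|g_k\|_1\lesssim\eps2^{Ck}$, such that $r_k=u-Wg_k$ satisfies
$$
[r_k]_n\lesssim\eps(1+k)^{-2}+A_n,\qquad\|r_k\|_{L^\infty(I_n,L^2)}\lesssim\eps2^{-ck}.
$$
\end{prop}

\step{Step 3: the gain.}
We apply it twice, with $k=\lfloor\theta^2n\rfloor$ and $k'=\lfloor\theta n\rfloor$, where $0<\theta<1$ will be chosen below. Since $\M$ is symmetric,
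\begin{align*}
u^n&=D_n(r_k,r_k)+D_n(Wg_k,2u-Wg_k)\\
&=D_n(r_k,r_k)+2D_n(Wg_k,r_{k'})+D_n\big(Wg_k,W(2g_{k'}-g_k)\big).
\end{align*}
The first term is estimated by \eqref{b1}. For the second we use \eqref{b2}, together with the bound $\|Wg_k\|_{L^\infty(I_n,L^6)}\lesssim\eps2^{Ck}2^{-n}$ given by \eqref{disp}. The third is an interaction of two free waves, to which Proposition \ref{prop:free} applies. Altogether,
$$
A_n\lesssim\eps^2(1+k)^{-4}+A_n^2+\eps^22^{Ck-ck'}+\eps^22^{Ck'-\gamma n/32}.
$$
The constants here do not depend on $\theta$. We fix $\theta$ so small that $C\theta<c/2$ and $C\theta<\gamma/64$. The last two terms then decay exponentially in $n$, and the first is $O(\eps^2(1+n)^{-4})$. By \eqref{crude}, the term $A_n^2$ is absorbed by the left-hand side if $\eps_0$ is small. This gives \eqref{goal}, hence \eqref{ind} for $\ell=n$ if $\eps_0$ is small.

\step{Step 4: conclusion.}
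The solution is global, and $\|u-Wf\|_X\le\sum_nA_n\lesssim\eps^2$. Its continuity in $L^2$ and its uniqueness follow from the Strichartz estimates in the proof of Lemma \ref{lem:str}, applied on short intervals. The profile $U(-t)u^\ell(t)$ vanishes before $I_\ell$, and is equal to a fixed function $h_\ell$ after $I_\ell$. By \eqref{crude}, $u_+=a(D)f+\sum_\ell h_\ell$ has the stated property.

Finally, $u|_{I_n}$ is a uniform limit of Picard iterates, and so depends holomorphically on $f$, by induction on $n$. The same holds for $h_n$, and for the uniformly convergent sum $u_+$. A bounded holomorphic map on a ball of a Banach space is the sum of its Taylor series.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dec}}

\step{Regularity of the solution.}
Write $\delta_hf=f(\cdot+h)-f$. We have $\|\delta_hf\|_p\le2\eps$ and $\|\delta_hf\|_2\lesssim\eps|h|^{\min(\sigma,1)}$. By interpolation and \eqref{lin}, there is $\beta>0$ such that $\|\delta_hWf\|_Y\lesssim\eps|h|^\beta$ for all $h$.

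Let $d_\ell=[\delta_hu]_\ell$ for $\ell\le n$. Since $\delta_hu^\ell=D_\ell(\delta_hu,\,u+u(\cdot+h))$, the estimate \eqref{b1} gives $\|\delta_hu^\ell\|_Y\lesssim\eps d_\ell$. Consequently
$$
d_\ell\le C\eps|h|^\beta+C\eps\sum_{\ell'\le\ell}d_{\ell'} .
$$
For $\eps_0$ small, this implies $d_\ell\le2C\eps|h|^\beta+\sum_{\ell'<\ell}d_{\ell'}$, and so $d_\ell\lesssim\eps2^\ell|h|^\beta$. Now $1-\Pi_\Lambda$ is an average of the operators $-\delta_h$ against a Schwartz function at scale $1/\Lambda$. Hence, for $\Lambda\ge1$,
\begin{equation}\label{hf}
\Big\|(1-\Pi_\Lambda)\Big(Wf+\sum_{\ell\le k}u^\ell\Big)\Big\|_Y\lesssim\eps2^k\Lambda^{-\beta}.
\end{equation}
We choose $\Lambda=2^{2k/\beta}$, which makes the right-hand side equal to $\eps2^{-k}$.

\step{Truncation of the data.}
Let $f^\flat=f\mathbf 1_{|f|\le\eps/\Lambda}$ and $f^\sharp=f-f^\flat$. Then $\|f^\sharp\|_1\le\eps\Lambda^{p-1}$, while $\|f^\flat\|_q\le\eps\Lambda^{-(1-p/q)}$ for $q=3/2$ and $q=2$. Since $p<3/2$, \eqref{lin} gives
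\begin{equation}\label{flat}
\|\Pi_\Lambda Wf^\flat\|_Y\lesssim\eps2^{-ck}.
\end{equation}

\step{The free wave.}
Define
$$
g_k=\Pi_\Lambda f^\sharp+\int_0^{2^k}\Pi_\Lambda U(-s)\M(u,u)(s)\,ds .
$$
Its spectrum lies in $B(0,2\Lambda)$. The symbol of $\Pi_\Lambda U(-s)$ has an $H^2$ norm $O(\Lambda^C\jb{s}^2)$, and this bounds the norm of that operator on $L^1$. As $\|\M(u,u)(s)\|_1\lesssim\|u(s)\|_2^2\lesssim\eps^2$, we find $\|g_k\|_1\lesssim\eps2^{Ck}$.

On $I_n$ we have $t\ge2^k$, and therefore
$$
r_k=\Pi_\Lambda Wf^\flat+(1-\Pi_\Lambda)\Big(Wf+\sum_{\ell\le k}u^\ell\Big)+\sum_{k<\ell\le n}u^\ell .
$$
The first two terms are $O(\eps2^{-ck})$ in $Y$, by \eqref{flat} and \eqref{hf}. The last sum is $O(\eps^22^{-k/4})$ in $L^\infty L^2$, by \eqref{crude}. By \eqref{ind}, its norm in $X$ is at most $C\eps(1+k)^{-2}+A_n$. \qed

\section{The case of an analytic phase and a smooth symbol}\label{sec:an}

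In practice, (N) is checked through a condition of finite type.

\begin{lem}\label{lem:ft}
Assume {\rm(H1)} and {\rm(H3)}. Suppose that there are $K,M\ge1$ such that, for each triple of indices,
\begin{equation}\label{ft}
w(\xi,\eta)^K\lesssim(\jb{\xi}\jb{\eta})^C\sum_{|\alpha|\le M}|\partial_\eta^\alpha\phi(\xi,\eta)| .
\end{equation}
Then {\rm(N)} holds for some $\gamma>0$.
\end{lem}

\begin{proof}
Fix $R$, $\xi$, $\delta$ as in (N), and let $0<\lambda\le1$. The set $\{w\le\lambda\}$ contributes $O(R^3\lambda)$ to the integral. At any other point of $B(0,R)$, \eqref{ft} provides an integer $0\le r\le M$ and a unit vector $e$ such that $|(e\cdot\nabla_\eta)^r\phi|\ge2\beta$, with $\beta=cR^{-C}\lambda^K$. This derivative remains at least $\beta$ in modulus on a ball of radius $cR^{-C}\beta$. We cover the set $\{w>\lambda\}\cap B(0,R)$ by $O(R^C\beta^{-3})$ such balls.

In each of them, $\{|\phi|\le\delta\}$ has measure $O((\delta/\beta)^{1/M})$. This is trivial if $\delta\ge\beta$. If $\delta<\beta$, the set is empty when $r=0$. When $r\ge1$, we use on each line parallel to $e$ the classical fact that, on an interval, $|F^{(r)}|\ge\beta$ implies $|\{|F|\le\delta\}|\le C_r(\delta/\beta)^{1/r}$; see \cite{CCW}.

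Since $w$ is bounded, the integral in (N) is $O(R^C(\lambda+\lambda^{-4K}\delta^{1/M}))$. We conclude by taking $\lambda=\delta^{1/(M(4K+1))}$.
\end{proof}

We can now state the characterization. For symbols in $C_0^\infty$ the nonlinearity is bounded on $L^2$, so that the profiles solve an ordinary differential equation in $L^2$.

\begin{thm}\label{thm:iff}
Let the $P_j$ be smooth and $m_{jkl}\in C_0^\infty(\R^6)$. Assume that, for each $(\eta,\zeta)\in\Supp m_{jkl}$, the functions $P_k$, $P_l$, $P_j$ are real analytic with invertible Hessians near $\eta$, $\zeta$, $\eta+\zeta$ respectively. Let $1\le p<3/2$. The following are equivalent.
\begin{itemize}
\item[(i)] The null condition of Definition \ref{df:null} holds.
\item[(ii)] If $\eps=\|u(0)\|_p+\|u(0)\|_2$ is small enough, the solution of \eqref{sys} is global and $\|u-U(\cdot)u(0)\|_X\lesssim\eps^2$.
\end{itemize}
In this case small solutions scatter in $L^2$, and the scattering map is the sum of its Taylor series.
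\end{thm}

\begin{proof}
We show here that (i) implies the other assertions. The converse is proved in Section \ref{sec:nec}.

\step{Reduction to the setting of Section \ref{sec:not}.}
Let $K_j$ be the compact set of the frequencies at which the $j$-th component enters or leaves some interaction. Choose $a_j\in C_0^\infty$, non-negative, equal to $1$ on $K_j$, and supported where $\Hess P_j$ is invertible. Take $\mu_{jkl}=m_{jkl}$. The part $(1-a(D))u(0)$ of the data evolves freely and is not seen by the nonlinearity, so we may discard it. What is left is $a(D)f$, with $f=\Pi_Ru(0)\in L^p\cap H^1$ for a fixed large $R$. We may also modify $P_j$ outside a large ball. Then (H1), (H2) and (H3) hold.

\step{Verification of \eqref{ft}.}
By compactness, it is enough to work near a point $(\xi_0,\eta_0)$ of the support of $w$. There $\phi$ is analytic. The sets
$$
Z_M=\{(\xi,\eta):\ \partial_\eta^\alpha\phi(\xi,\eta)=0\text{ for all }|\alpha|\le M\}
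$$
are the real parts of a decreasing sequence of analytic subsets of a fixed complex neighbourhood, and such a sequence is locally stationary. Thus, for $M$ large, $Z_M$ coincides near $(\xi_0,\eta_0)$ with the set of totally resonant points.

If $(\xi_0,\eta_0)\notin Z_M$, \eqref{ft} is clear near this point. Otherwise the inequality of \L ojasiewicz \cite[Theorem 6.4]{BM} gives, locally and for some $K$,
$$
\operatorname{dist}\big((\xi,\eta),Z_M\big)^K\lesssim\sum_{|\alpha|\le M}|\partial_\eta^\alpha\phi(\xi,\eta)| .
$$
By (i), the Lipschitz function $w$ vanishes on $Z_M$, so $w\lesssim\operatorname{dist}(\cdot,Z_M)$. This proves \eqref{ft}. Lemma \ref{lem:ft} and Theorem \ref{thm:main} give the conclusion.
\end{proof}

\section{Optimality of the estimates}\label{sec:opt}

We work under the assumptions of Theorem \ref{thm:iff}. Fix $(j,k,l)$, and functions $f,g$ whose Fourier transforms are smooth and supported near $\eta_0$ and $\xi_0-\eta_0$, where $m_{jkl}(\eta_0,\xi_0-\eta_0)\ne0$. Consider
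$$
v(t)=\int_0^te^{-i(t-s)P_j(D)}\,T_{m_{jkl}}\big(e^{-isP_k(D)}f,e^{-isP_l(D)}g\big)\,ds .
$$
The integrand is $O(\jb{s}^{-3/2})$ in $L^2$. Hence $e^{itP_j(D)}v(t)$ converges in $L^2$ to a function $h$, given by
\begin{equation}\label{h}
\widehat h(\xi)=\int_0^\infty\!\!\int e^{is\phi(\xi,\eta)}A(\xi,\eta)\,d\eta\,ds,\qquad A=m_{jkl}(\eta,\xi-\eta)\widehat f(\eta)\widehat g(\xi-\eta).
\end{equation}

\begin{lem}\label{lem:dual}
Let $2\le q<\infty$. If $\liminf_{t\to\infty}t^{3(\frac12-\frac1q)}\|v(t)\|_q<\infty$, then $\widehat h\in L^q$ near $\xi_0$.
\end{lem}

\begin{proof}
Let $B$ be a small ball centred at $\xi_0$, on which $\nabla P_j$ is a diffeomorphism, and let $\widehat\varphi\in C_0^\infty(B)$. By stationary phase \cite[Chapter VIII]{Stein},
$$
|e^{-itP_j(D)}\varphi(x)|\le Ct^{-3/2}\big|\widehat\varphi\big((\nabla P_j)^{-1}(x/t)\big)\big|+C_\varphi t^{-5/2}\jb{x/t}^{-4},
$$
where the first term is zero for $x/t\notin\nabla P_j(B)$, and $C$ does not depend on $\varphi$. Therefore
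$$
\limsup_{t\to\infty}t^{-3(\frac12-\frac1q)}\|e^{-itP_j(D)}\varphi\|_{q'}\le C\|\widehat\varphi\|_{q'}.
$$
Since $\langle h,\varphi\rangle=\lim_{t\to\infty}\langle v(t),e^{-itP_j(D)}\varphi\rangle$, H\"older's inequality gives $|\langle h,\varphi\rangle|\lesssim\|\widehat\varphi\|_{q'}$, and we conclude by duality.
\end{proof}

\subsection{Necessity of the null condition}\label{sec:nec}

We finish the proof of Theorem \ref{thm:iff}. Assume (ii), and suppose that $(\xi_0,\eta_0)$ is totally resonant with $m_{jkl}(\eta_0,\xi_0-\eta_0)\ne0$. The map
$$
b(\eta)=\nabla_\xi\phi(\xi_0,\eta)=\nabla P_j(\xi_0)-\nabla P_l(\xi_0-\eta)
$$
is a local diffeomorphism, so after moving $\eta_0$ slightly we have $b(\eta_0)\ne0$. Choose $\widehat f,\widehat g\ge0$, positive at $\eta_0$ and $\xi_0-\eta_0$. Take their supports so small that $\phi(\xi_0,\cdot)=0$ and $b\ne0$ on $\Supp\widehat f$, and that the argument of $A$ varies by less than $\pi/2$.

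Apply (ii) to the data $\eps u_0$, with $u_0$ in the Schwartz class, divide by $\eps^2$, and let $\eps\to0$ on each interval $I_n$. This shows that the quadratic term of the expansion of $u$ belongs to $X$. By polarization, and the symmetry of the symbols, $v\in X$. So there are times $t_n\in I_n$ with $\|v(t_n)\|_3\lesssim t_n^{-1/2}$, and Lemma \ref{lem:dual} gives $\widehat h\in L^3$ near $\xi_0$.

Let $\psi\in C_0^\infty$ be such that $\Psi(y)=\int e^{iy\cdot\omega}\psi(\omega)\,d\omega$ is non-negative, with $\Psi(0)>0$. Set
$$
J(\rho)=\rho^{-2}\int\widehat h(\xi)\,\psi\Big(\frac{\xi-\xi_0}\rho\Big)\,d\xi .
$$
By H\"older's inequality, $|J(\rho)|\lesssim\|\widehat h\|_{L^3(B(\xi_0,C\rho))}$, which tends to $0$ with $\rho$. On the other hand, the substitutions $\xi=\xi_0+\rho\omega$ and $s=\tau/\rho$ in \eqref{h} give
$$
J(\rho)=\int_0^\infty\!\!\iint e^{i\tau\phi(\xi_0+\rho\omega,\eta)/\rho}A(\xi_0+\rho\omega,\eta)\psi(\omega)\,d\omega\,d\eta\,d\tau .
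$$
As $\rho\to0$, the function $\phi(\xi_0+\rho\omega,\eta)/\rho$ converges to $\omega\cdot b(\eta)$ with all its derivatives in $\omega$. Since $b\ne0$, the inner integral is $O(\jb{\tau}^{-2})$ uniformly for small $\rho$. By dominated convergence,
$$
J(\rho)\longrightarrow\int A(\xi_0,\eta)\int_0^\infty\Psi(\tau b(\eta))\,d\tau\,d\eta .
$$
The integral in $\tau$ is positive, so this limit is not zero. This contradiction proves (i). \qed

\subsection{The exponent $3$}

The null condition gives no control in any stronger Lebesgue or weighted norm.

\begin{prop}\label{prop:q}
Let $3<q<\infty$. There is a system satisfying the assumptions of Theorem \ref{thm:iff} and the null condition, which has arbitrarily small Schwartz data for which
$$
t^{3(\frac12-\frac1q)}\|u(t)\|_q\to\infty\qquad\text{and}\qquad\jb{x}^{\frac32-\frac3q}u_+\notin L^2 .
$$
\end{prop}

\begin{proof}
Let $M\ge2$ be an integer such that $\frac1{2M}<\frac13-\frac1q$, and take
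$$
P_1=|\xi|^2+|\xi|^{2M},\qquad P_2=-|\xi|^2,\qquad P_3=|\xi|^2+\xi_1 .
$$
The only non-zero symbols are $m_{312}$ and $m_{321}$. They are non-negative, supported near the origin and positive there. The phase
$$
\phi_{312}=\xi_1+2|\xi|^2-2\xi\cdot\eta-|\eta|^{2M}
$$
has no totally resonant point. With the data $(f,g,0)$, where $\widehat f,\widehat g\ge0$ are positive at $0$, the solution is global and $u_3=2v$.

Here $A\ge0$, and $\partial_{\xi_1}\phi\sim1$ on its support. Taking the real part in \eqref{h} gives
$$
\operatorname{Re}\int\widehat h(\xi)\chi(\xi/\rho)\,d\xi=\pi\int\!\!\int_{\{\phi(\cdot,\eta)=0\}}A(\xi,\eta)\chi(\xi/\rho)\,\frac{d\sigma(\xi)}{|\nabla_\xi\phi|}\,d\eta .
$$
For $\rho$ small and $|\eta|^{2M}\le\rho/4$, the surface $\{\phi(\cdot,\eta)=0\}$ meets $B(0,\rho)$ in a set of area at least $c\rho^2$. So the right-hand side is at least $c\rho^{2+3/(2M)}$. If $\widehat h$ were in $L^q$ near $0$, the left-hand side would be $O(\rho^{3-3/q})$, contradicting the choice of $M$. The two assertions follow from Lemma \ref{lem:dual} and from the embedding $H^{3/2-3/q}\subset L^q$.
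\end{proof}

\subsection{The exponent $3/2$ and the dimension}

For $P=|\xi|^2$, the scaling $f\mapsto\lambda^2f(\lambda x)$ preserves $\sup_TT^{1/4}\|U(\cdot)f\|_{L^4([T,\infty),L^3)}$. If $p>3/2$, it sends $f$ to $0$ in $L^p\cap H^\sigma$ as $\lambda\to0$. So for $p>3/2$, even free waves are not bounded in $X$ by the norm of their data. We do not treat the endpoint $p=3/2$.

In dimension two the null condition is not sufficient. For $P_1=2|\xi|^2$, $P_2=|\xi|^2$, and $u_2$ forced by $u_1^2$, the phase is $-|\xi-2\eta|^2$, which has no totally resonant point. By stationary phase in $\eta$, the integral over $\eta$ in \eqref{h} is then equivalent to $cA(\xi,\xi/2)/s$, and $\|u_2(t)\|_2$ grows like $\log t$.

\section{Applications - Scattering for resonant systems}\label{sec:app}

\subsection{The scalar equation}

For a single equation without complex conjugates, no assumption on resonances is needed, nor is analyticity.

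\begin{thm}\label{thm:scalar}
Let $P\in C^\infty(\R^3)$ be real, with $\det\Hess P$ nowhere zero, and let $m\in C_0^\infty(\R^6)$. Let $1\le p<3/2$. The solutions of
$$
\partial_tu+iP(D)u=T_m(u,u)
$$
with small data in $L^p\cap L^2$ are global and scatter in $L^2$. The scattering map is the sum of its Taylor series.

More generally, {\rm(N)} follows from {\rm(H1)} and {\rm(H3)} whenever all the functions $\det\Hess P_j$ have one and the same sign on the supports of the $a_j$.
\end{thm}

\begin{proof}
We begin with the last statement. Let $H=\Hess P_k(\eta)$ and $H'=\Hess P_l(\xi-\eta)$, at a point where $w\ne0$. Since the dimension is odd,
$$
|\det H-\det(-H')|=|\det H|+|\det H'|\gtrsim(\jb{\xi}\jb{\eta})^{-C}.
$$
The left-hand side is at most $C(\jb{\xi}\jb{\eta})^C|H+H'|$, and $H+H'=-\nabla_\eta^2\phi$. So \eqref{ft} holds with $M=2$.

For the first statement, $\det\Hess P$ has a constant sign. We make the same reduction as in the proof of Theorem \ref{thm:iff}, and apply Theorem \ref{thm:main}.
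\end{proof}

This gives the convergence of the series written at the end of \cite{BG}. Its quadratic term is the limit, as $t\to\infty$, of the pseudo-products with symbols $m\,(e^{it\phi}-1)/(i\phi)$. Up to a factor $i$, this is $m$ times the finite part of $1/\phi$ introduced there.

\subsection{Algebraic dispersion relations}

Recall that a Nash function is a smooth function with a semialgebraic graph. Such a function is analytic.

\begin{prop}\label{prop:nash}
Assume {\rm(H1)} and {\rm(H3)}, and let the $P_j$ be Nash functions on $\R^3$. Suppose that, whenever $m_{jkl}\not\equiv0$, there is no $\xi$ such that $\phi_{jkl}(\xi,\cdot)\equiv0$. Then {\rm(N)} holds.
\end{prop}

\begin{proof}
The ring of Nash functions on $\R^6$ is Noetherian \cite[Section 8.7]{BCR}. Hence the ideal generated by all the $\partial_\eta^\alpha\phi$ is generated by those of order at most some $M$. By analyticity and the assumption, these have no common zero. The function $(\sum_{|\alpha|\le M}|\partial_\eta^\alpha\phi|^2)^{-1}$ is then continuous and semialgebraic on $\R^6$, and so has polynomial growth \cite[Proposition 2.6.2]{BCR}. This gives \eqref{ft}.
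\end{proof}

\subsection{Anisotropic Klein-Gordon systems}

\begin{thm}\label{thm:kg}
For $1\le j\le N$, let $A_j$ be a positive definite symmetric matrix, $b_j\in\R^3$, $M_j>0$, and let $Q_j$ be a quadratic form on $\R^N$. Let $1<p<3/2$ and $\sigma>0$. If $(\varphi,\partial_t\varphi)|_{t=0}$ is small in
$$
(W^{1,p}\cap H^{1+\sigma})\times(L^p\cap H^\sigma),
$$
then the system
$$
(\partial_t+b_j\cdot\nabla)^2\varphi_j-\operatorname{div}(A_j\nabla\varphi_j)+M_j^2\varphi_j=Q_j(\varphi)
$$
has a global solution. It belongs to $X$, and is asymptotic in $L^2$ to a solution of the linear system.
\end{thm}

\begin{proof}
Let $\omega_j(\xi)=(M_j^2+\xi\cdot A_j\xi)^{1/2}$ and
$$
u_j^\pm=\tfrac12\big(\varphi_j\pm i\,\omega_j(D)^{-1}(\partial_t+b_j\cdot\nabla)\varphi_j\big).
$$
Then $\varphi_j=u_j^++u_j^-$, and the $u_j^\pm$ solve a system \eqref{sys} with
$$
P_j^\pm=b_j\cdot\xi\pm\omega_j,\qquad a_j^\pm=\omega_j^{-1},
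$$
and constant symbols $\mu$. The data have the form $a(D)f$, with $f$ small in $L^p\cap H^\sigma$.

The hypothesis (H3) is clear, and (H1) follows from $\det\Hess\omega_j=M_j^2(\det A_j)\,\omega_j^{-5}$. For (H2), a translation and a linear change of variables reduce matters to $\omega=\jb{\xi}$. On the dyadic block of frequency $\lambda\ge1$, the operator $e^{it\jb{D}}$ maps $L^1$ to $L^\infty$ with norm $O(\lambda^{5/2}|t|^{-3/2})$; see \cite{Br}. It therefore maps $L^{3/2}$ to $L^3$ with norm $O(\lambda^{5/6}|t|^{-1/2})$, and the factor $\omega^{-1}$ makes these bounds summable.

By Proposition \ref{prop:nash}, it remains to exclude that $\phi(\xi,\cdot)\equiv0$. This identity would mean, for some choice of signs, that
$$
\pm\omega_k(\eta)\pm\omega_l(\xi-\eta)=L(\eta):=P_j^\pm(\xi)-b_k\cdot\eta-b_l\cdot(\xi-\eta)\qquad\text{for all }\eta .
$$
Isolating $\omega_k$ and squaring, we see that $L(\eta)\omega_l(\xi-\eta)$ is a polynomial in $\eta$. As $\omega_l^2$ is an irreducible polynomial, it is not the square of a rational function, and so $L\equiv0$. Then $\omega_k(\eta)=\omega_l(\xi-\eta)$ for all $\eta$. Comparing the points where the two sides are minimal gives $\xi=0$. But then $L(0)=\pm M_j\ne0$, a contradiction.
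\end{proof}

\subsection{Schr\"odinger systems and mixed systems}

Let $P_j(\xi)=\xi\cdot A_j\xi+b_j\cdot\xi+c_j$, where the symmetric matrices $A_j$ are invertible and of any signature. Take $a_j=1$ and constant symbols. Then (H1)--(H3) hold, and $\phi_{jkl}(\xi,\cdot)\equiv0$ exactly when
$$
A_k+A_l=0,\qquad 2A_l\xi=b_k-b_l,\qquad P_j(\xi)=c_k+P_l(\xi).
$$
If no interaction present in the system satisfies these three relations, Theorem \ref{thm:main} gives scattering for small data in $L^p\cap H^\sigma$. This covers the nonlinearity $\alpha u^2+\beta\bar u^2$ of \cite{HN,GMS}, now without weights. It also covers the three-wave system of quadratic optics, in which
$$
A_j=\operatorname{diag}\Big(\frac1{2k_j},\frac1{2k_j},\beta_j\Big),\qquad k_1,k_2>0,\quad k_3=k_1+k_2,
$$
and $u_1,u_2,u_3$ are forced by $u_3\overline{u_2}$, $u_3\overline{u_1}$, $u_1u_2$. Indeed the first relation fails for each of these terms, whatever the values of $\beta_j\ne0$, $b_j$ and $c_j$.

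Finally, different types of dispersion may be coupled. In the Yukawa system
$$
i\partial_t\psi+\Delta\psi=\varphi\psi,\qquad\partial_t^2\varphi-\Delta\varphi+\varphi=\pm|\psi|^2,
$$
the phases of the first equation are not polynomial in $\eta$. Those of the second are independent of $\eta$ only for $\xi=0$, and are then equal to $\pm1$. Proposition \ref{prop:nash} and Theorem \ref{thm:main} therefore apply.

\end{document}
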